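\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Problem}[Theorem]{Problem}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Zp}{\mathbb Z_p}

\title{Krohn-Rhodes Complexity Is Not Elementary,\\ Even for Wilson Monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

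\begin{abstract}
We prove that no algorithm whose running time is bounded by a fixed tower of exponentials computes the Krohn-Rhodes complexity of a finite semigroup, even up to a factor $1+o(1)$. For each $n\ge 1$, deciding whether the complexity is at most $n$ is hard for $n$-fold exponential space when the input is an automaton, and for $(n-1)$-fold exponential space when it is a multiplication table. In particular, complexity one is PSPACE-hard for tables. The bounds for tables also hold for the Wilson monoids of pairwise balanced designs with block sizes 2 and 3.
\end{abstract}

\section{Introduction}

This paper is about how hard it is to compute the Krohn-Rhodes complexity of a finite semigroup. We show that no tower of exponentials of fixed height bounds the time required, and that the full difficulty is already present in the monoids of morphisms of pairwise balanced designs.

By the Krohn-Rhodes Theorem \cite{KR65}, every finite semigroup $S$ divides an iterated wreath product of finite groups and finite aperiodic semigroups. The least number of groups needed is the complexity $c(S)$ \cite{KR68}. For over half a century the main question of finite semigroup theory was whether $c(S)$ can be computed; see \cite{qtheory}. A long series of computable bounds, from those of Rhodes and Tilson \cite{RT71,RT72} to that of Henckell, Rhodes and Steinberg \cite{HRS}, led to the decision procedures of Margolis, Rhodes and Schilling \cite{MRS1,MRS2}. It remains to ask what any such procedure must cost. The only lower bound known to us comes from complexity zero: Cho and Huynh \cite{CH} proved that aperiodicity of an automaton is PSPACE-complete. For a multiplication table, aperiodicity is easy to test, and we know of no earlier hardness result at any level.

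Margolis, Rhodes and Silva \cite{MRSi} brought complexity into design theory. They introduced the Wilson monoid $W(X)$ of a pairwise balanced design $X$, made up of the morphisms of $X$ in the sense of Wilson \cite{Wilson}, and proposed to study its decompositions through the geometry of $X$. Their final theorem computes the complexity of $W(X)$ when just one block has more than two points. Our results show how far the general problem is from having a solution of this kind.

We prove that each level of complexity costs a further exponential. Deciding whether the complexity is at most $n$ is $n$-EXPSPACE-hard for automata (Theorem \ref{automata}), and for $n\ge1$ it is $(n-1)$-EXPSPACE-hard for multiplication tables (Theorem \ref{tables}). Thus, for tables, complexity one is PSPACE-hard and complexity two provably cannot be decided in polynomial time. It follows that complexity is not computable in elementary time, and we show that it cannot even be approximated in elementary time with error $o(c(S))$ (Theorem \ref{main}). In particular, no bound for complexity that is computable in elementary time is asymptotically exact. The statements for tables carry over to Wilson monoids (Theorem \ref{wilson}). We prove lower bounds only, and nothing below depends on \cite{HRS,MRS1,MRS2}.

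The key construction is a token that moves around a cycle of prime length $p$. At each position sits a small automaton, which reads a piece of the input and tells the token to stay, to advance or to disappear. The pieces accepted by all $p$ automata form two languages, which may be exponentially more complicated than any one automaton. Suppose that the small automata have complexity at most $n+1$. We show that the token can be followed with complexity $n+1$ exactly when these two languages can be separated with complexity $n$. A separating automaton predicts the moves, and one group adds up the predictions. A prediction can be wrong only if some position of the cycle is fatal, and a nontrivial rotation of a prime cycle with a point removed is nilpotent. So the errors are corrected without another group. Iterating this step produces the tower.

Several ingredients have earlier sources. Checking a computation by many small automata is due to Kozen \cite{Kozen}, and arranging them in a cycle of prime length is the method of \cite{CH}, which is our base case. The idempotents in Lemma \ref{erase} play the same part as in the lower bounds of \cite{RT71,RT72}. Inseparable languages are the language form of pointlike sets \cite{Henckell,Almeida}. Place and Zeitoun \cite{PZ} tagged the transitions of an automaton in order to pass from automata to small monoids, an idea that we adapt in Theorem \ref{tables}. Gaining one exponential at each step of an induction goes back to Meyer and Stockmeyer \cite{Stock}, and the last section uses a gluing construction in the manner of Hedrl\'in and Pultr \cite{HP}.

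\section{Complexity and Automata}

In this section we fix notation and recall the facts that we need. All semigroups, apart from free ones, and all alphabets are finite. A semigroup is {\em aperiodic} if its subgroups are trivial, or equivalently if it satisfies $x^N=x^{N+1}$ for large $N$. We say that $S$ {\em divides} $T$ if $S$ is a quotient of a subsemigroup of $T$. Transformation semigroups act on the right, and in a wreath product the right-hand factor acts independently of the left-hand one. The {\em complexity} $c(S)$ is the least $n$ such that $S$ divides a wreath product
\[
A_n\wr G_n\wr\cdots\wr A_1\wr G_1\wr A_0
\]
with the $A_i$ aperiodic and the $G_i$ groups. The following facts can be found in \cite[Chapter 4]{qtheory}. The last is the Ideal Theorem \cite[Theorem 4.9.17]{qtheory}.

\begin{Theorem}\label{facts}
\begin{itemize}
\item[(i)] If $S$ divides $T$, then $c(S)\le c(T)$. For nonempty $S$ and $T$ we have $c(S\times T)=\max\{c(S),c(T)\}$. Adjoining an identity or a zero does not change complexity.
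\item[(ii)] A wreath product $(P,S)\wr(Q,T)$ has complexity at most $c(S)+c(T)$.
\item[(iii)] If $c(S)\le m+1+n$ with $m,n\ge0$, then $S$ divides a wreath product $(P,U)\wr(G,G)\wr(Q,T)$ with $c(U)\le m$, $G$ a group and $c(T)\le n$.
\item[(iv)] If $I$ is an ideal of $S$, then $c(S)\le c(S/I)+c(I)$.
\end{itemize}
\end{Theorem}

An {\em automaton} $\A$ over $\Sigma$ is a finite set of states on which each letter of $\Sigma$ acts as a total map. We write $M(\A)$ for its transition monoid, $c(\A)$ for $c(M(\A))$, and $u\equiv_{\A}v$ if the words $u$ and $v$ induce the same map. If $\A$ has an initial state, then $\A^\circ$ is the subautomaton of states reachable from it. Let $\A$ have state set $Q$ and let $\B$ be an automaton over $Q\times\Sigma$. The {\em cascade} $\B\circ\A$, in which $\B$ is {\em on top of} $\A$, is given by $(r,q)a=(r(q,a),qa)$.

\begin{Lemma}\label{auto}
\begin{itemize}
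\item[(i)] We have $c(\B\circ\A)\le c(\B)+c(\A)$. If $\A$ has $h$ states, then $|M(\B\circ\A)|\le h^h|M(\B)|^h$. The complexity of a direct product or disjoint union of automata is the maximum of their complexities. Passing to a subautomaton or a homomorphic image does not increase complexity.
\item[(ii)] Adding letters that act as the identity or as constant maps does not change complexity.
\item[(iii)] If $c(\C)\le m+1+n$ with $m,n\ge0$, then there is a cascade $\U\circ(\G\circ\T)$ with $c(\U)\le m$, $M(\G)$ a group and $c(\T)\le n$, such that nonempty words acting equally on the cascade act equally on $\C$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) The transition monoids in question embed in a wreath product, embed in a direct product, or are quotients of the given one.

(ii) Let $I$ be the set of constant maps. It is an aperiodic ideal of $M(\A)\cup I$, and the Rees quotient divides $M(\A)$ with a zero adjoined. Apply Theorem \ref{facts}(iv).

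(iii) Apply Theorem \ref{facts}(iii) to $M(\C)$ and lift each letter to the wreath product.
\end{proof}

\begin{Definition}
A finite family $(K_\gamma)$ of languages over $\Sigma$ is {\em $n$-inseparable} if for every automaton $\T$ over $\Sigma$ with $c(\T)\le n$ there are words $w_\gamma\in K_\gamma$ that all induce the same map on $\T$. A pair $(K_0,K_1)$ that is not $n$-inseparable is {\em $n$-separable}.
\end{Definition}

If $K_0$ and $K_1$ take the initial state of $\T$ into disjoint sets of states and $c(\T^\circ)\le n$, then the pair is $n$-separable. Conversely, every $n$-separable pair has such an automaton: let the transition monoid of a separating automaton act on itself by right multiplication.

\begin{Lemma}\label{pull}
Let $\mu:\Sigma^*\to\Delta^*$ be a morphism and let $u,v\in\Delta^*$. Suppose that $u\,\mu(L_t)\,v\subseteq K_t$ for $t=0,1$. If $(K_0,K_1)$ is $n$-separable, then so is $(L_0,L_1)$.
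\end{Lemma}

\begin{proof}
On an automaton separating $K_0$ from $K_1$, let each $a\in\Sigma$ act as $\mu(a)$. The new transition monoid is a submonoid of the old one. If $x$ and $y$ act equally on the new automaton, then $u\mu(x)v$ and $u\mu(y)v$ act equally on the old one.
\end{proof}

\section{Rotation Automata}

A {\em tester} is an automaton with an initial state $\iota$ and two disjoint sets of states $F_0,F_1$. It {\em accepts $w$ with type $t$} if $\iota w\in F_t$. Let $p$ be a prime. A {\em panel} over $\Delta$ is a family $(\B_i)_{i\in\Zp}$ of testers over $\Delta$ such that no word is accepted with type 0 by one tester and with type 1 by another. The {\em unanimous language} $K_t$ of the panel consists of the words that all its testers accept with type $t$.

Let $\#$ and $\$$ be two letters not in $\Delta$. Whenever these symbols are introduced, they denote fresh letters.

\begin{Definition}
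The {\em rotation automaton} $\R$ of the panel has alphabet $\Delta\cup\{\#,\$\}$. Its states are a sink $\bot$, fixed by all letters, and the pairs $(i,q)$ with $q$ a state of $\B_i$. Put $\rho_i=(i,\iota_i)$, where $\iota_i$ is the initial state of $\B_i$. For $a\in\Delta$ we set
\[
(i,q)a=(i,qa),\qquad (i,q)\#=\rho_i,\qquad
(i,q)\$=\begin{cases}\rho_{i+t}&\text{if $q$ lies in the set $F_t$ of $\B_i$,}\\ \bot&\text{if $q$ lies in neither set.}\end{cases}
\]
The initial state is $\rho_0$, and the {\em position languages} are $P_r=\{w\mid \rho_0w=\rho_r\}$, $r\in\Zp$.
\end{Definition}

We begin with the upper bound.

\begin{Lemma}\label{holes}
Let $N_p$ consist of the identity of $\Zp$ and all restrictions of translations of $\Zp$ to proper subsets. Then $N_p$ is an aperiodic monoid of partial maps.
\end{Lemma}

\begin{proof}
A product of elements of $N_p$ is a restriction of a translation, and it is total only if every factor is the identity. So $N_p$ is a monoid. Restrictions of the identity are idempotent. Since $p$ is prime, every orbit of a nonzero translation is all of $\Zp$, so its restriction to a proper subset has empty $p$th power.
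\end{proof}

\begin{Proposition}\label{upper}
\begin{itemize}
\item[(i)] Let $n\ge0$. If every tester has complexity at most $n+1$ and $(K_0,K_1)$ is $n$-separable, then $c(\R^\circ)\le n+1$.
\item[(ii)] If every tester is aperiodic and $K_1=\emptyset$, then $c(\R^\circ)=0$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) Choose an automaton $\T$ over $\Delta$ with $c(\T)\le n$, an initial state $\iota$, and a function $\pi$ from its states to $\{0,1\}$ such that $\pi(\iota w)=t$ for $w\in K_t$. Extend $\T$ and the $\B_i$ by letting $\#$ and $\$$ send every state to the initial state. By Lemma \ref{auto}(ii), their complexities do not change.

On top of $\T$ put an automaton $\G$ with state set $\Zp$ and initial state 0. On the letter $\$$ it adds the value of $\pi$ at the current state of $\T$, and on other letters it does nothing. Let
\[
\LL=\Big((\G\circ\T)\times\prod_{i\in\Zp}\B_i\Big)^{\circ}.
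\]
Then $c(\LL)\le n+1$. Every state of $\LL$ has the form
\begin{equation}\label{state}
(g,\ \iota w,\ (\iota_iw)_{i\in\Zp})\qquad\text{with } g\in\Zp,\ w\in\Delta^*.
\end{equation}

On top of $\LL$ put an automaton $\N$ with states $\Zp\cup\{\bot\}$, initial state 0 and sink $\bot$. Letters other than $\$$ do nothing. When $\LL$ is in the state \eqref{state}, the letter $\$$ acts by
\[
y\longmapsto\begin{cases}y+t-\pi(\iota w)&\text{if $\B_{y+g}$ accepts $w$ with type $t$,}\\ \bot&\text{if $\B_{y+g}$ does not accept $w$.}\end{cases}
\]
This depends only on the state \eqref{state}. All testers that accept $w$ do so with the same type $t$, so as a partial map on $\Zp$ it is a restriction of a translation. If it is total, then $w\in K_t$, so $\pi(\iota w)=t$ and the map is the identity. Hence it lies in $N_p$. By Lemma \ref{holes}, $\N$ is aperiodic, and so $c(\N\circ\LL)\le n+1$.

Send a state of $\N\circ\LL$ with top coordinate $y\in\Zp$ and lower coordinate \eqref{state} to $(y+g,\iota_{y+g}w)$, and send the states with top coordinate $\bot$ to $\bot$. This map commutes with the letters of $\Delta$ and with $\#$. It also commutes with $\$$, because that letter adds $t-\pi(\iota w)$ to $y$ and $\pi(\iota w)$ to $g$, and produces $\bot$ exactly when $\R$ does. The initial state is sent to $\rho_0$. Therefore $\R^\circ$ is a homomorphic image of $(\N\circ\LL)^\circ$.

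(ii) Repeat the argument with $\T$ a one-state automaton and $\pi=0$. Then every letter acts trivially on $\G$, so $\LL$ is aperiodic.
\end{proof}

The lower bound uses the letter $\#$, which discards what the current tester has read. Given languages $K_\gamma\subseteq\Delta^*$, a {\em $\gamma$-round} is a word $x\#w\$$ with $x\in(\Delta\cup\{\#\})^*$ and $w\in K_\gamma$.

\begin{Lemma}\label{erase}
Let $m,n\ge0$, and let $(K_\gamma)_{\gamma\in\Gamma}$ be an $n$-inseparable family over $\Delta$ with a distinguished index $0\in\Gamma$. Let $\C$ be an automaton over $\Delta\cup\{\#,\$\}$ with $c(\C)\le m+1+n$. Then there are words $v_\gamma$ and an automaton $\E$ over $\Gamma$ with $c(\E)\le m$ such that:
\begin{itemize}
\item[(i)] $v_\gamma$ is a $\gamma$-round followed by some number of $0$-rounds;
\item[(ii)] if $\gamma_1\cdots\gamma_r\equiv_{\E}\gamma'_1\cdots\gamma'_s$, then $v_0v_{\gamma_1}\cdots v_{\gamma_r}\equiv_{\C}v_0v_{\gamma'_1}\cdots v_{\gamma'_s}$.
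\end{itemize}
\end{Lemma}

\begin{proof}
Take $\U\circ(\G\circ\T)$ as in Lemma \ref{auto}(iii). Choose words $w_\gamma\in K_\gamma$ that act equally on $\T$, and choose $k\ge1$ such that $(\#w_0)^k$ is idempotent on $\T$. Let $g=|M(\G)|$ and consider the $\gamma$-round
\[
u_\gamma=(\#w_0)^k(\#w_\gamma)^{kg}\$ .
\]
After $(\#w_0)^k$ has been read, $\T$ is in a state $q$ fixed by $(\#w_\gamma)^k$. The latter word acts on the states of $\G\circ\T$ over $q$ by an element of the group $M(\G)$, so its $g$th power fixes them. Hence every $u_\gamma$ acts on $\G\circ\T$ as $(\#w_0)^k\$$ does.

Choose $l\ge1$ such that $u_0^l$ induces an idempotent $e$ on $\G\circ\T$, and put $v_\gamma=u_\gamma u_0^{l-1}$. Then (i) holds and every $v_\gamma$ induces $e$. The states of $\E$ are those states of $\U\circ(\G\circ\T)$ whose lower coordinate is fixed by $e$, and $\gamma$ acts as $v_\gamma$. Thus $\E$ is a disjoint union, over the fixed points of $e$, of automata whose letters act by elements of $M(\U)$. So $c(\E)\le m$. Since $v_0$ takes every state of the cascade to a state of $\E$, (ii) follows.
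\end{proof}

\begin{Proposition}\label{lower}
Let $K_0,K_1$ be the unanimous languages of a panel.
\begin{itemize}
\item[(i)] If $n\ge0$ and $(K_0,K_1)$ is $n$-inseparable, then $(P_r)_{r\in\Zp}$ is $(n+1)$-inseparable.
\item[(ii)] If $K_1\ne\emptyset$, then $(P_r)_{r\in\Zp}$ is $0$-inseparable.
\end{itemize}
\end{Proposition}

\begin{proof}
A $t$-round takes $\rho_i$ to $\rho_{i+t}$ for every $i$.

(i) Let $c(\C)\le n+1$ and apply Lemma \ref{erase} with $\Gamma=\{0,1\}$ and $m=0$. As $\E$ is aperiodic, the words $v_0v_1^j$ act equally on $\C$ for all large $j$. But $v_0v_1^j\in P_{j\bmod p}$.

(ii) If $w\in K_1$, then $(\#w\$)^j\in P_{j\bmod p}$. For large $j$ these words act equally on any given aperiodic automaton.
\end{proof}

Note that if $(P_r)$ is $n$-inseparable, then $c(\R^\circ)>n$, since $\R^\circ$ separates $P_0$ from $P_1$.

\begin{Example}
Let $p=2$ and $\Delta=\{a\}$. Let both testers be the two-state counter that accepts $a^j$ with type $j\bmod 2$. The unanimous languages are $1$-separable but $0$-inseparable. So the four-state automaton $\R^\circ$ has complexity exactly 2.
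\end{Example}

\section{Scramblers and Hidden Letters}

A panel can check a long computation, provided that the computation is written in the input. We need to write it so that automata of complexity $n+1$ can read it and automata of complexity $n$ cannot.

Let $\HH$ be an automaton over $\Lambda$ with an initial state $\iota$ and a labelling $\theta$ of its states by a finite nonempty set $\Gamma$. Put $H_\gamma=\{w\mid\theta(\iota w)=\gamma\}$. We call $\HH$ an {\em $n$-scrambler for $\Gamma$} if $(H_\gamma)_{\gamma\in\Gamma}$ is $n$-inseparable.

\begin{Lemma}\label{scr}
For every $n\ge0$ and every $\Gamma$ there is an $n$-scrambler for $\Gamma$ of complexity at most $n+1$.
\end{Lemma}

\begin{proof}
For $n=0$, count a single letter modulo $|\Gamma|$. For the inductive step, take such an $n$-scrambler for $\{0,1\}$ and view it as a tester. Form a panel from $p\ge|\Gamma|$ copies of it. The unanimous languages are $(n+1)$-separable and $n$-inseparable. By Propositions \ref{upper} and \ref{lower}, $c(\R^\circ)\le n+2$ and the position languages are $(n+1)$-inseparable. Label the states of $\R^\circ$ so that every element of $\Gamma$ labels some $\rho_r$.
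\end{proof}

Now let $B$ and $\Gamma$ be disjoint alphabets, whose letters we call {\em visible} and {\em hidden}. Let $\beta:(B\cup\Gamma)^*\to(B\cup\{\ast\})^*$ be the morphism that fixes visible letters and replaces each hidden letter by a new letter $\ast$.

Fix $n\ge0$ and a scrambler $\HH$ as in Lemma \ref{scr}, over a new alphabet $\Lambda$. Put $\Delta=B\cup\Lambda\cup\{\ast\}$. Define $\delta:\Delta^*\to(B\cup\Gamma)^*$ by reading from left to right while running $\HH$. A letter of $\Lambda$ is fed to $\HH$ and produces no output. A letter $b\in B$ produces $b$, and $\ast$ produces the label of the current state of $\HH$. In the last two cases $\HH$ is then reset to $\iota$.

For a tester $\A$ over $B\cup\Gamma$, let $\widehat\A$ be the cascade that feeds this output to $\A$. It accepts $w$ with type $t$ exactly when $\A$ accepts $\delta(w)$ with type $t$. By Lemma \ref{auto}, $c(\widehat\A)\le c(\A)+n+1$.

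\begin{Proposition}\label{step}
Let $(\A_i)$ be a panel of aperiodic testers over $B\cup\Gamma$ with unanimous languages $J_0,J_1$. Let $\R$ be the rotation automaton of the panel $(\widehat\A_i)$.
\begin{itemize}
\item[(i)] If $(\beta(J_0),\beta(J_1))$ is $n$-separable, then $c(\R^\circ)\le n+1$.
\item[(ii)] Otherwise the position languages of $\R$ are $(n+1)$-inseparable.
\end{itemize}
\end{Proposition}

\begin{proof}
The testers $\widehat\A_i$ have complexity at most $n+1$, and their unanimous languages are $K_t=\delta^{-1}(J_t)$. By Propositions \ref{upper} and \ref{lower}, it is enough to show that $(K_0,K_1)$ is $n$-separable if and only if $(\beta(J_0),\beta(J_1))$ is.

The map $\beta\delta$ is the morphism that erases the letters of $\Lambda$, and it takes $K_t$ into $\beta(J_t)$. So one implication follows from Lemma \ref{pull}.

Conversely, let $\T$ separate $K_0$ from $K_1$, with $c(\T)\le n$. Choose words $h_\gamma\in H_\gamma$ that act equally on $\T$, and let $h$ be one of them. Let $\mu$ be the morphism that fixes $B$ and sends $\ast$ to $h\ast$. For $x\in J_t$, replace each hidden letter $\gamma$ of $x$ by $h_\gamma\ast$. The resulting word $\widehat x$ satisfies $\delta(\widehat x)=x$, so $\widehat x\in K_t$. Moreover $\widehat x\equiv_{\T}\mu(\beta(x))$. Thus $\T$ separates $\mu(\beta(J_0))$ from $\mu(\beta(J_1))$, and Lemma \ref{pull} applies again.
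\end{proof}

Scramblers also make complexity additive, which we shall use to widen gaps. Let $\HH$ be any automaton over $\Lambda$ with initial state $\iota$ and labelling $\theta$ by $\Gamma$. Let $\A$ be an automaton over $\Gamma$ in which a letter $0$ acts as the identity. Define $\A[\HH]$ over $\Lambda\cup\{\#,\$\}$ by
\[
(q,h)a=(q,ha)\quad(a\in\Lambda),\qquad (q,h)\#=(q,\iota),\qquad (q,h)\$=(q\,\theta(h),\iota).
\]

\begin{Lemma}\label{add}
We have $c(\A[\HH])\le c(\A)+c(\HH)$. If $\HH$ is an $n$-scrambler and $c(\A)\ge1$, then $c(\A[\HH])\ge c(\A)+n+1$.
\end{Lemma}

\begin{proof}
The first statement follows from Lemma \ref{auto}. If the second fails, apply Lemma \ref{erase} to $(H_\gamma)$ and $\C=\A[\HH]$, with $m=c(\A)-1$. The word $v_0v_{\gamma_1}\cdots v_{\gamma_r}$ takes $(q,\iota)$ to $(q\gamma_1\cdots\gamma_r,\iota)$. So words that act equally on $\E$ act equally on $\A$. This gives $c(\A)\le c(\E)\le m$, a contradiction.
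\end{proof}

\section{Traces of Computations}

We now construct the panels. Call an automaton with a sink {\em $\ell$-local} if the image of each word of length $\ell$ contains at most one state other than the sink.

\begin{Lemma}\label{local}
An $\ell$-local automaton $\A$ is aperiodic. If it has $h$ states and $d\ge2$ letters, then $|M(\A)|\le(h+1)d^{\ell}$.
\end{Lemma}

\begin{proof}
The identity of a nontrivial subgroup of $M(\A)$ would be induced by a word of length at least $\ell$. The subgroup would then act faithfully on an image with at most two states while fixing the sink, which is impossible. There are fewer than $d^\ell$ words of length less than $\ell$. The action of a word $uv$ with $|u|=\ell$ is determined by $u$ and by where $v$ sends the non-sink state in the image of $u$, if there is one.
\end{proof}

Let $\D$ be a tester over $B$, in which we allow letters to act as partial maps. Suppose that its states are words of a fixed length $s$ over an alphabet $\Gamma_0$. Let $L_t$ be the language that it accepts with type $t$, and take $\Gamma=\Gamma_0\cup\{\tau_0,\tau_1\}$ as the hidden alphabet. The {\em trace} of a word $b_1\cdots b_k\in L_t$ is
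\begin{equation}\label{trace}
C_0\,b_1\,C_1\,b_2\cdots b_k\,C_k\,\tau_t ,
\end{equation}
where $C_0$ is the initial state and $C_j$ is the successor of $C_{j-1}$ under $b_j$. We call the $C_j$ the {\em rows} of the trace. Let $J_t$ be the set of traces of words in $L_t$.

\begin{Lemma}\label{traces}
The pair $(\beta(J_0),\beta(J_1))$ is $n$-separable if and only if $(L_0,L_1)$ is.
\end{Lemma}

\begin{proof}
Erasing $\ast$ takes $\beta(J_t)$ to $L_t$. In the other direction, $\beta(J_t)=\ast^s\,\mu(L_t)\,\ast$, where $\mu(b)=b\ast^s$. Apply Lemma \ref{pull} twice.
\end{proof}

A {\em reading machine} over $\Sigma$ is a deterministic one-tape Turing machine $U$ with three {\em waiting states} $\omega_0,\omega_1,\omega_2$ and a state $q_a$ for each $a\in\Sigma$. Put $B=\Sigma\cup\{\diamond\}$. The letter $\diamond$ fixes each waiting configuration and performs one step on any other configuration. A letter $a\in\Sigma$ is defined only on waiting configurations, where it changes the state to $q_a$.

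Start $U$ with a word $x$ on its tape, and suppose that it stays within the first $s\ge|x|$ cells whatever word of $B^*$ is read. Write configurations as words of length $s$ over a fixed alphabet $\Gamma_0$, recording the state in the scanned cell. The reachable configurations form a tester $\D$ as above, with $F_t$ consisting of those in state $\omega_t$, for $t=0,1$.

\begin{Lemma}\label{panel}
Fix $U$. Given $x$, $s$ and a prime $p\ge s$, with $s$ and $p$ in unary, one can construct in logarithmic space a panel of $p$ aperiodic testers over $B\cup\Gamma$ whose unanimous languages are the trace languages $J_0,J_1$ of $\D$.
\end{Lemma}

\begin{proof}
Write $C[i]$ for the $i$th letter of $C$, and let $C[0]$ and $C[s+1]$ be blank. There is a partial function $\lambda$, depending only on $U$, with the following property. A reachable configuration $C$ has a successor under $b$ exactly when $\lambda(b,C[i-1],C[i],C[i+1])$ is defined for all $1\le i\le s$, and these values are then the letters of the successor.

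For $1\le i\le s$, the $i$th tester accepts with type $t$ the words of the shape \eqref{trace}, with arbitrary $C_j\in\Gamma_0^s$ and $b_j\in B$, such that:
\begin{itemize}
\item $C_0[i]$ is the $i$th letter of the initial configuration;
\item $C_j[i]=\lambda(b_j,C_{j-1}[i-1],C_{j-1}[i],C_{j-1}[i+1])$ for $1\le j\le k$;
\item if $C_k[i]$ records a state, then this state is $\omega_t$.
\end{itemize}
Repeat one tester to bring their number up to $p$. The type of an accepted word is given by its last letter, so we have a panel. By induction on $j$, a word passes all the tests with type $t$ exactly when it lies in $J_t$.

The states of the $i$th tester are a sink, one accepting state for each type, and certain records. Every letter takes an accepting state to the sink, and so does any violation of the shape or of the conditions. A record lists the number of letters read in the current row and those of its letters in positions $i-1,i,i+1$ that have been read. Unless the row is the first, it also lists the last visible letter and the letters in these positions of the previous row. There are $O(s)$ states, and the transitions are computable in logarithmic space.

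Consider a word of length $2s+2$ that takes some state to a state other than the sink. Either it ends in some $\tau_t$, or it contains two visible letters and hence the whole previous row. In both cases it determines the state reached. So the tester is $(2s+2)$-local, and it is aperiodic by Lemma \ref{local}.
\end{proof}

Put $\exp_0(m)=m$ and $\exp_{n+1}(m)=2^{\exp_n(m)}$. The class $n$-EXPSPACE consists of the languages decidable in space $\exp_n(q(|x|))$ for some polynomial $q$. Thus $0$-EXPSPACE is PSPACE. The next theorem carries out the induction.

\begin{Theorem}\label{tower}
Let $n\ge0$ and let $Z$ belong to $n$-EXPSPACE. There are an alphabet $\Sigma$ and a logarithmic space algorithm that constructs from each word $x$ a rotation automaton $\R_x$ over $\Sigma$, on $p\ge|\Sigma|+3$ testers, such that:
\begin{itemize}
\item[(i)] if $x\in Z$, then $c(\R_x^\circ)\le n$;
\item[(ii)] if $x\notin Z$, then the position languages of $\R_x$ are $n$-inseparable.
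\end{itemize}
In particular, $(P_0,P_1)$ is $n$-separable if and only if $x\in Z$.
\end{Theorem}

\begin{proof}
In both the base case and the inductive step we apply Lemma \ref{panel} to a fixed machine, with $s$ polynomial in $|x|$. The alphabet $\Sigma$ of the resulting rotation automaton does not depend on $x$, $s$ or $p$. We take for $p$ the least prime that is at least $\max\{s,|\Sigma|+3\}$. It is polynomially bounded and can be found in logarithmic space.

Let $n=0$. Take a reading machine over the empty alphabet that decides $Z$ in polynomial space, stopping in $\omega_0$ if $x\in Z$ and in $\omega_1$ otherwise. Then $J_1=\emptyset$ exactly when $x\in Z$. The rotation automaton of the panel in Lemma \ref{panel} has the required properties by Propositions \ref{upper}(ii) and \ref{lower}(ii).

Assume the theorem for $n$. Let $Z$ be decidable in space $\exp_{n+1}(q(|x|))$, where $q$ has nonnegative integer coefficients. Let $x'$ be $x$ followed by $2^{q(|x|)}$ copies of a new symbol. Then $Z'=\{x'\mid x\in Z\}$ belongs to $n$-EXPSPACE. Let $\R'$ be the automaton that the inductive hypothesis for $Z'$ assigns to $x'$. Its alphabet $\Sigma'$ is fixed, and its position languages $P'_0,P'_1$ are $n$-separable exactly when $x\in Z$.

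The states of $\R'$ have names of length polynomial in $|x|$. Its transitions and its states $\rho_0,\rho_1$ can be computed from $x$ in polynomial space. Indeed, we run the logarithmic space algorithm on $x'$, recomputing each input symbol when it is needed and keeping only the relevant part of the output. Hence there is a reading machine $U$ over $\Sigma'$, independent of $x$, that works in polynomial space as follows. It keeps $x$ and a state of $\R'$ on its tape, starting with $\rho_0$. On receiving a letter $a$ it applies $a$ to the stored state. After the initialization and after each update, it waits in $\omega_0$ if the stored state is $\rho_0$, in $\omega_1$ if it is $\rho_1$, and in $\omega_2$ otherwise.

Let $L_0,L_1$ be the languages of the associated tester $\D$. Erasing $\diamond$ takes $L_t$ into $P'_t$. If $N$ is the number of configurations, then $\diamond^N\mu(P'_t)\subseteq L_t$, where $\mu(a)=a\diamond^N$. By Lemmas \ref{pull} and \ref{traces}, the pair $(\beta(J_0),\beta(J_1))$ is $n$-separable exactly when $x\in Z$.

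Let $\R_x$ be the automaton of Proposition \ref{step} for the panel of Lemma \ref{panel}. It satisfies (i) and (ii) for $n+1$. The scrambler depends only on $n$ and $U$, so $\R_x$ is constructed in logarithmic space.
\end{proof}

\section{The Cost of Computing Complexity}

We can now prove the lower bounds. Hardness always refers to polynomial time many-one reductions.

\begin{Theorem}\label{automata}
Let $n\ge0$ and $k\ge1$, and let $Z$ belong to $n$-EXPSPACE. From a word $x$ one can construct in polynomial time an automaton $\A$, over a fixed alphabet, such that $c(\A)\le kn$ if $x\in Z$ and $c(\A)\ge k(n+1)$ if $x\notin Z$. In particular, deciding whether an automaton has complexity at most $n$ is $n$-EXPSPACE-hard.
\end{Theorem}

\begin{proof}
Let $\HH=\R_x^\circ$ be given by Theorem \ref{tower}, and let $\Gamma=\Sigma\cup\{\#,\$,0\}$, with three new letters. As $p\ge|\Gamma|$, we can label the states of $\R_x$ so that every element of $\Gamma$ labels some $\rho_r$. If $x\in Z$, then $c(\HH)\le n$. If $x\notin Z$, then $\HH$ is an $n$-scrambler, and in particular $c(\HH)\ge n+1$.

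Put $\A_1=\HH$ and $\A_{j+1}=\A_j[\HH]$. Here $\A_j$ is regarded as an automaton over $\Gamma$, with the missing letters acting as the identity. By Lemma \ref{add}, $\A=\A_k$ has the required complexity. Its size is polynomial because $k$ is fixed.
\end{proof}

A transition monoid may be exponentially larger than its automaton, so multiplication tables need a further argument.

\begin{Theorem}\label{tables}
Let $n\ge1$. Deciding from its multiplication table whether a finite monoid has complexity at most $n$ is $(n-1)$-EXPSPACE-hard. In particular, the problem is PSPACE-hard for $n=1$, and it cannot be solved in polynomial time for any $n\ge2$.
\end{Theorem}

\begin{proof}
Let $Z$ belong to $(n-1)$-EXPSPACE and take $\R_x$ from Theorem \ref{tower}. View it as a tester $\D$ with $F_t=\{\rho_t\}$, and name its states by binary words of length $s=O(\log(|x|+2))$. By Lemma \ref{traces}, the trace languages of $\D$ give a pair $(\beta(J_0),\beta(J_1))$ that is $(n-1)$-separable exactly when $x\in Z$.

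These trace languages are accepted by a single tester $\A$. It is built as in Lemma \ref{panel}, except that a record holds the whole previous row, the last visible letter and the part of the current row read so far. It has $2^{O(s)}$ states and is $(2s+2)$-local. By Lemma \ref{local}, $M(\A)$ is aperiodic and has size polynomial in $|x|$.

Apply Proposition \ref{step}, at level $n-1$, to the panel consisting of two copies of $\A$. We obtain a rotation automaton $\R$, over a fixed alphabet, such that $c(\R^\circ)\le n$ exactly when $x\in Z$.

It remains to bound $M(\R)$. The scrambler is fixed, so $m=|M(\widehat\A)|$ is polynomial by Lemma \ref{auto}(i). Words over the alphabet $\Delta$ of $\widehat\A$ induce at most $m$ maps on $\R$. Any other word has the form $wzuw'$, where $w,w'\in\Delta^*$, $z\in\{\#,\$\}$, and $u$ is empty or ends in $\#$ or $\$$. Its action is determined by $z$, by the actions of $w$ and $w'$ on $\widehat\A$, and by the map $\{\rho_0,\rho_1\}\to\{\rho_0,\rho_1,\bot\}$ induced by $u$. Hence $|M(\R)|\le m+18m^2$. The table of $M(\R^\circ)$ can therefore be computed in polynomial time by closing the generators under multiplication.

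The last assertion holds because EXPSPACE properly contains PSPACE.
\end{proof}

An algorithm runs in {\em elementary time} if it takes at most $\exp_h(N)$ steps on inputs of size $N$, for some fixed $h$. We come to the main result.

\begin{Theorem}\label{main}
Krohn-Rhodes complexity is not computable in elementary time. More strongly, if $\varepsilon(m)=o(m)$, then no elementary time algorithm computes from the table of every finite monoid $S$ a number $a(S)$ with $|a(S)-c(S)|\le\varepsilon(c(S))$.
\end{Theorem}

\begin{proof}
Suppose that such an algorithm runs in time $\exp_h(N)$, and put $n=h+2$. By the space hierarchy theorem, some $Z$ in $n$-EXPSPACE does not belong to $(h+1)$-EXPSPACE. Choose $C\ge0$ with $\varepsilon(m)\le C+m/(4n+4)$ for all $m$, and choose an integer $k>4C$.

Given $x$, construct the automaton $\A$ of Theorem \ref{automata} and compute the table of $S=M(\A)$, in exponential time. If $x\in Z$, then
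\[
a(S)\le kn+k/4+C<k(n+\tfrac12).
\]
If $x\notin Z$, then
\[
a(S)\ge k(n+1)-k/4-C>k(n+\tfrac12).
\]
So $Z$ is decided in time $\exp_{h+1}(q(|x|))$ for some polynomial $q$, a contradiction.
\end{proof}

\section{Wilson Monoids of Designs With Block Sizes 2 and 3}

A {\em pairwise balanced design} (PBD) $X$ is a finite set of points with a family of {\em blocks}, each of size at least 2, such that two distinct points lie in exactly one block. A {\em subsystem} is a set that contains the block through any two of its points. A partial map $f$ of the points to themselves belongs to the {\em Wilson monoid} $W(X)$ if, for every subsystem $A$, the set $f^{-1}(A)$ together with the points outside the domain of $f$ is a subsystem. As in \cite{MRSi}, these maps are composed from right to left.

We use Wilson's criterion (\cite[Proposition 7.1]{Wilson}, \cite[Proposition 6.3]{MRSi}). It says that $f\in W(X)$ if and only if the complement of the domain is a subsystem and, for each block $A$, either $|f(A)|\le1$ or $f$ maps all of $A$ injectively into a block. The elements of $W(X)$ with at most one value form an aperiodic ideal $I(X)$.

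A Steiner triple system is a PBD whose blocks have size 3. It is {\em subsystem-free} if its proper subsystems have at most 3 points. Up to isomorphism, more than $10^{10}$ of the systems on 19 points are subsystem-free, and fewer than $2\cdot10^5$ of all the systems on 19 points have a nontrivial automorphism \cite{KO,KOTZ}; see also \cite[Section 8]{MRSi}. Fix six pairwise non-isomorphic subsystem-free systems $Y_0,\dots,Y_5$ on 19 points with no nontrivial automorphisms. Each has 57 blocks, and a block meets 25 blocks including itself. So in each $Y_i$ we can fix an ordered triple of disjoint blocks. We also number the points of these blocks.

The next lemma is a variant of \cite[Proposition 8.3]{MRSi}.

\begin{Lemma}\label{simple}
Let $X$ be a PBD with blocks of size at most 3, let $Y$ be a subsystem isomorphic to some $Y_i$, and let $f\in W(X)$. Then either $|f(Y)|\le1$, or $f$ maps all of $Y$ isomorphically onto a subsystem of $X$.
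\end{Lemma}

\begin{proof}
Assume that $|f(Y)|\ge2$. Let $D$ be the set of points of $Y$ outside the domain, and put $E_y=f^{-1}(y)\cap Y$. Take distinct $y,y'\in f(Y)$. A block joining $E_y$ to $E_{y'}$ is mapped bijectively onto a block $\{y,y',y''\}$, which therefore lies in $f(Y)$. Each of $D\cup E_y$, $D\cup E_{y'}$ and $D\cup E_{y''}$ is a proper subsystem of $Y$, and so has at most 3 points. Their union is a subsystem with at most 9 points, and hence with at most 3. Thus $D=\emptyset$ and $|E_y|=1$, and the lemma follows.
\end{proof}

\begin{Proposition}\label{design}
Let $N$ be a finite monoid generated by $a$ and $b$, such that $x,xa,xb$ are distinct for all $x\in N$. From its table and generators one can construct in polynomial time a PBD $X$ with block sizes 2 and 3 such that $W(X)$ is the disjoint union of $I(X)$ and a submonoid isomorphic to $N$. In particular, $c(W(X))=c(N)$.
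\end{Proposition}

\begin{proof}
Take disjoint numbered sets of three points, called {\em ports}: $e_1,e_2,e_3$, and $v_x,z_{x,1},z_{x,2},z_{x,3}$ for each $x\in N$. Attach the following copies of the $Y_i$, called {\em pieces}, by identifying their three chosen blocks with the listed ports:
\begin{itemize}
\item one copy of $Y_0$ on $(e_1,e_2,e_3)$;
\item for each $x\in N$ and $i=1,2,3$, a copy of $Y_i$ on $(e_i,v_x,z_{x,i})$;
\item for each $x\in N$, a copy of $Y_4$ on $(z_{x,1},z_{x,2},v_{xa})$ and a copy of $Y_5$ on $(z_{x,1},z_{x,3},v_{xb})$.
\end{itemize}
The other ten points of a piece are {\em private} to it. Since $x,xa,xb$ are distinct, two pieces share at most one port. Adding every uncovered pair as a block gives a PBD $X$ in which the pieces are subsystems.

We claim that a subsystem $Z$ which is a Steiner triple system on 19 points is a piece. Any two points of $Z$ lie in a common piece. If $Z$ has a private point, it is therefore contained in, and equal to, the piece of that point. Otherwise $Z$ meets each piece in a proper subsystem, and so in at most 3 points. A port $z_{x,i}$ lies in at most three pieces, so if $Z$ met it we would have $|Z|\le7$. Two ports $v_x$ never lie in a common piece. Hence $Z$ is contained in the union of $e_1,e_2,e_3$ and one $v_x$, which has only 12 points. This proves the claim.

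Let $f\in W(X)$. If $f$ embeds one piece, then by Lemma \ref{simple} it embeds every piece sharing a port with that one, and so it embeds all pieces. We have two cases.

{\bf Case 1:} $f$ embeds every piece. By the claim and the choice of the $Y_i$, each piece is mapped to a copy of the same $Y_i$ by the unique isomorphism, which respects the order and the numbering of the ports. Thus $f(v_x)=v_{\varphi(x)}$ for some map $\varphi:N\to N$. The copies of $Y_1,Y_2,Y_3$ give $f(z_{x,i})=z_{\varphi(x),i}$. The copies of $Y_4$ and $Y_5$ then give $\varphi(xa)=\varphi(x)a$ and $\varphi(xb)=\varphi(x)b$. So $\varphi$ is left multiplication by $m=\varphi(1)$, and $m$ determines $f$.

Conversely, for $m\in N$, fix the copy of $Y_0$ and map each piece indexed by $x$ to the corresponding piece indexed by $mx$. These maps agree on the ports and define a total map $f_m$. It takes blocks of size 3 onto blocks, so $f_m\in W(X)$ by Wilson's criterion. The $f_m$ are distinct, lie outside $I(X)$, and satisfy $f_mf_{m'}=f_{mm'}$.

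{\bf Case 2:} $f$ takes at most one value on each piece. Let $y$ be a value of $f$, and mark the ports on which it is taken. If $y$ is taken on a piece, then the points of that piece outside the domain form a proper subsystem, so at least two of its ports are marked. Hence, if two ports of a piece are unmarked, so is the third. If $e_1,e_2,e_3,v_1$ were all unmarked, then, since $a$ and $b$ generate $N$, all ports would be unmarked, and $y$ would not be a value. So every value of $f$ is taken on one of these four ports. Any two of them lie in a common piece, and therefore $f\in I(X)$.

Finally, $W(X)/I(X)$ is $N$ with a zero adjoined, so $c(W(X))=c(N)$ by Theorem \ref{facts}.
\end{proof}

\begin{Theorem}\label{wilson}
Let $n\ge1$. Given a PBD $X$ with block sizes 2 and 3, it is $(n-1)$-EXPSPACE-hard to decide whether $c(W(X))\le n$. No elementary time algorithm computes $c(W(X))$ from $X$, even with error $o(c(W(X)))$.
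\end{Theorem}

\begin{proof}
The automata constructed in Theorems \ref{automata} and \ref{tables} have fixed alphabets. Let $\A$ be such an automaton, over $\{a_1,\dots,a_r\}$. Let $\T$ have states $1,\dots,r$, with $ja=\min\{j+1,r\}$ and $jb=1$. Both letters preserve order, so $\T$ is aperiodic. Put $\A$ on top of $\T$, letting $a$ do nothing and letting $b$ act as $a_j$ when $\T$ is in state $j$. Take the direct product with a counter modulo 3, to which $a$ adds 1 and $b$ adds 2. Let $N$ be the transition monoid of the result.

The counter shows that $x,xa,xb$ are distinct for all $x\in N$. On the states where $\T$ is in state 1, the word $a^{j-1}b$ simulates $a_j$, so $M(\A)$ divides $N$. By Lemma \ref{auto},
\[
c(\A)\le c(N)\le\max\{c(\A),1\}\qquad\text{and}\qquad |N|\le 3r^r|M(\A)|^r.
\]
Proposition \ref{design} now produces, in time polynomial in $|M(\A)|$ and the size of $\A$, a design $X$ with $c(W(X))=c(N)$. For every $m\ge1$ we have $c(W(X))\le m$ if and only if $c(\A)\le m$. So the proofs of Theorems \ref{tables} and \ref{main} apply with $W(X)$ in place of $M(\A)$.
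\end{proof}

The opposite monoid of $N$ also satisfies the hypothesis of Proposition \ref{design}. Hence the theorem holds equally for the reverse complexity considered in \cite[Section 9]{MRSi}. We end with two questions that our method leaves open.

\begin{Problem}
For multiplication tables, is complexity one decidable in polynomial space? Can the complexity of a finite semigroup be approximated within a constant factor in elementary time?
\end{Problem}

\end{document}
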